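\documentclass[paper=letter,DIV=10]{scrartcl}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[unicode]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Vect}{Vect}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}

\title{Structurally stable families of vector fields with arbitrarily many parameters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
V.\,Arnold conjectured that generic finite-parameter families of vector fields on the two-sphere are structurally stable.
The conjecture is known to fail already for three parameters, and families with more parameters can have functional invariants.

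We prove that the conjecture holds, for every number of parameters, in the open set of vector fields that cannot be approximated by fields with an expanding saddle, a triple saddle, or a semi-stable cycle.
No condition is imposed on separatrices: arbitrary polycycles and sparkling connections are allowed.
Every field in this set has a finite-parameter versal deformation.
We also show that each of the three excluded objects, taken alone, is enough to produce an open set of structurally unstable families.
\end{abstract}

\section{Introduction}

By the classical theorems of Andronov, Pontryagin and Peixoto, structural stability is a generic property of vector fields on $S^2$, see~\cite{ALGM}.
V.\,Arnold~\cite[Sec.~I.3.2.8]{AAIS} conjectured that the same is true for finite-parameter families, provided that the conjugating homeomorphisms are allowed to be discontinuous in the parameter.
He also conjectured that degeneracies of finite codimension have versal deformations.

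Stability of generic one-parameter families was established in~\cite{So,MP,IS,St,GIS}.
For two-parameter bifurcations see~\cite{Du,Do} and the references there.
With three parameters the conjecture is false.
Yu.\,Ilyashenko, Yu.\,Kudryashov and I.\,Schurov~\cite{IKS} found a numerical invariant in unfoldings of the polycycle ``tears of the heart'', and further invariants of these unfoldings appear in~\cite{IMS}.
N.\,Goncharuk, Yu.\,Kudryashov and N.\,Solodovnikov~\cite{GKS} found one in unfoldings of ``ears'' and ``glasses''.
Goncharuk and Kudryashov~\cite{GK} obtained arbitrarily many numerical invariants with four parameters, and functional invariants with five.

All these examples use \emph{sparkling connections}: when a polycycle is broken, a separatrix that was winding onto it forms infinite sequences of connections.
They leave open the question of where Arnold's conjecture remains true, and in particular whether many interacting sequences of connections are compatible with stability.
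We answer this question for classes of vector fields defined by conditions on singular points and closed orbits.

A hyperbolic saddle is \emph{dissipative} if the divergence at this point is negative, and \emph{expanding} if it is positive.
A \emph{triple saddle} is a singular point with one negative eigenvalue and with the equation $\dot x=cx^3+\dots$, $c>0$, on the center manifold.
Let $\D$ be the open set of vector fields that cannot be approximated by fields with an expanding saddle, a triple saddle, or a semi-stable cycle.
An explicit description is given in Definition~\ref{def:D}.
We prove the following.

\begin{description}
\item[Theorem~\ref{thm:stable}:] For any number of parameters, structurally stable families are open and dense among families with values in $\D$.
\item[Theorem~\ref{thm:versal}:] Every vector field in $\D$ has a finite-parameter versal deformation.
\item[Theorem~\ref{thm:unstable}:] Arnold's conjecture fails once we allow a single expanding saddle, a single semi-stable cycle, or a single triple saddle.
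\end{description}

Thus $\D$ cannot be enlarged by admitting one more type of singular point or closed orbit.
Reversing time gives a second class with the same properties.

The set $\D$ contains degeneracies of every codimension.
Its fields may have any number of saddle-nodes and connections, and any number of polycycles with separatrices winding onto them.
For instance, it contains fields with ``tears of the heart'' formed by dissipative saddles.
It also contains every field with negative divergence on a multiply connected domain that points inwards on the boundary and has only singular points of multiplicity at most two, once each hole is filled by a source.
So sparkling connections do not cause instability by themselves.
The first case of Theorem~\ref{thm:unstable} is essentially the example of~\cite{GKS}.
The other two cases, in which all hyperbolic saddles are dissipative, appear to be new.

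The proof of Theorem~\ref{thm:stable} does not describe bifurcation diagrams.
Instead of tracking infinitely many connections, we follow the finitely many stable separatrices backwards in time.
To each of them we attach a Melnikov integral, regarded as a $1$-form on the parameter space.
Contraction of area makes this form continuous even where connections accumulate.
These forms define a continuous vector field in the parameter space along which no bifurcation occurs, and we integrate it as in Thom's isotopy lemma.

\section{Preliminaries}

\subsection{Families and equivalences}

Let $\Vect$ be the space of $C^\infty$ vector fields on $S^2$.
A \emph{family} is a smooth map $V\colon B\to\Vect$, $\alpha\mapsto v_\alpha$, where $B$ is a compact manifold, possibly with boundary.
All spaces carry the $C^\infty$ topology.
An \emph{unfolding} of $v$ is a germ of a smooth map $(\R^k,0)\to(\Vect,v)$.
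Two vector fields are \emph{equivalent} if an orientation preserving homeomorphism of $S^2$ maps the oriented orbits of one onto those of the other.

\begin{definition}
Families $V$ and $\tilde V$ with base $B$ are \emph{weakly equivalent} if there is a homeomorphism $h$ of $B$ such that $v_\alpha$ is equivalent to $\tilde v_{h(\alpha)}$ for all $\alpha$.
A family is \emph{structurally stable} if it is weakly equivalent to all families in some neighbourhood of it.

An unfolding $\{v_\alpha\}$ of $v$ is a \emph{versal deformation} if for every unfolding $\{u_\beta\}$ of $v$ there is a germ of a continuous map $g$, $g(0)=0$, such that $u_\beta$ is equivalent to $v_{g(\beta)}$.
\end{definition}

Structurally stable families form an open set by definition.

\subsection{Dissipative vector fields}

Consider a singular point with eigenvalues $-\kappa<0\le\mu<\kappa$.
We call it \emph{saddle-like} in the following three cases, which have multiplicities $1$, $2$ and $3$.
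\begin{itemize}
\item It is a \emph{saddle}: $\mu>0$.
\item It is a \emph{saddle-node}: $\mu=0$, and $\dot x=cx^2+\dots$, $c\ne0$, on the center manifold.
\item It is a \emph{triple node}: $\mu=0$, and $\dot x=-cx^3+\dots$, $c>0$, on the center manifold.
\end{itemize}

\begin{definition}\label{def:D}
A vector field belongs to $\D$ if all its closed orbits are hyperbolic, and each singular point is a hyperbolic sink or source, a weak focus with non-zero first Lyapunov value, or a saddle-like point.
\end{definition}

\begin{lemma}\label{lem:area}
A field $v\in\D$ has finitely many singular points and closed orbits.
Let $M$ be the complement of small open neighbourhoods, with boundaries transverse to $v$, of its sources, repelling cycles and weak foci.
Then $\dv v<0$ on $M$ with respect to some area form $\omega$.
The set $\D$ is open.
\end{lemma}

\begin{proof}
The singular points are isolated, so their number is finite.
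By the Poincar\'e recurrence theorem and the Poincar\'e--Bendixson theorem, every invariant probability measure is carried by singular points and closed orbits.

Suppose there are infinitely many repelling cycles, and let $\mathfrak m$ be a weak limit of the invariant probability measures on them.
Then $\int\dv v\,d\mathfrak m\ge0$.
Each source, weak focus and closed orbit has a neighbourhood that meets no other closed orbit.
Hence $\mathfrak m$ is carried by the remaining singular points, where the divergence is negative.
This contradiction shows that $M$ is a compact surface with boundary.

The next step is the duality argument of~\cite{Su}.
Multiplying an area form by $e^F$ adds $L_vF$ to the divergence.
If none of the resulting functions is negative on $M$, the Hahn--Banach theorem gives a probability measure $\mathfrak m$ on $M$ with $\int\dv v\,d\mathfrak m\ge0$ and $\int L_vF\,d\mathfrak m=0$ for all smooth $F$.
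The last condition means that $\mathfrak m$ is invariant.
This is impossible, since the divergence has negative mean on each singular point and closed orbit in $M$.

By the divergence theorem, no closed orbit bounds a disc in $M$, and no two bound an annulus in $M$.
So there are finitely many closed orbits.
A field close to $v$ also has negative divergence on $M$, so its closed orbits in $M$ are hyperbolic.
Near the singular points of $v$ and in the removed neighbourhoods, only the objects listed in Definition~\ref{def:D} can appear.
Thus $\D$ is open.
\end{proof}

Definition~\ref{def:D} agrees with the description in the introduction.
Indeed, consider a singular point that is not on the list.
If its divergence is non-negative and its determinant is non-positive, it can be perturbed to an expanding saddle.
If it is a weak focus with zero first Lyapunov value, it generates a cycle of multiplicity two.
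Otherwise it is semi-hyperbolic with negative divergence, and it is a triple saddle or can be perturbed to one.
A non-hyperbolic closed orbit can be perturbed to a cycle of multiplicity two.

\subsection{Separatrices}

Fix $v\in\D$, together with $M$ and $\omega$.
All fields $w$ below are so close to $v$ that they are transverse to $\partial M$ and satisfy $\dv w\le-c<0$ on $M$.
Let $\Gamma$ be the part of $\partial M$ where they enter $M$.
An orbit crosses $\Gamma$ at most once, at its \emph{entrance point}.

The \emph{stable separatrices} of a saddle-like point are the two branches of its strong stable manifold; we use this name for triple nodes too.
Its \emph{unstable separatrices} are the orbits that tend to it in backward time.
A stable separatrix $s$ is \emph{free} if it has an entrance point, which we denote by $e_s$.
It is a \emph{connection} if it is also an unstable separatrix.

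\begin{lemma}\label{lem:dichotomy}
Points whose backward $w$-orbits reach $\Gamma$ are open and dense in every transversal in $M$.
Every stable separatrix of $w$ is either free or a connection.
\end{lemma}

\begin{proof}
The points whose backward orbits stay in $M$ form a compact set.
It has zero area, because the backward flow expands area exponentially.
Hence it contains no arc of a transversal.

Suppose that a stable separatrix $s$ stays in $M$ and that its $\alpha$-limit set contains a regular point.
In backward time, $s$ crosses a transversal through this point in a monotone convergent sequence $y_1,y_2,\dots$
The arc of $s$ from $y_{n+2}$ to $y_n$ and the segments $[y_{n+2},y_{n+1}]$, $[y_{n+1},y_n]$ bound a disc.
The flow enters it through the first segment and leaves through the second.
These discs have disjoint interiors, so they lie in $M$ for large $n$.
By the divergence theorem, the flux through $[y_{n+1},y_n]$ then increases with $n$, although the length of this segment tends to zero.
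So the $\alpha$-limit set of $s$ is a singular point, and $s$ is a connection.
\end{proof}

\subsection{Transversal families}\label{sub:transversal}

Let $\{w_z\}$ be an unfolding of $v$.
We fix an integer $r$ that exceeds the number of parameters by at least three.

Let $p$ be a saddle-like point of $v$ of multiplicity $m$.
The Lyapunov--Schmidt reduction and the Malgrange preparation theorem give smooth maps $\pi_p(x,z)\in S^2$ and $a_p(z)\in\R^{m-1}$, $a_p(0)=0$, with the following property.
The singular points of $w_z$ near $p$ are the points $\pi_p(x,z)$, where $x$ runs over the real roots of the polynomial
\[
x,\qquad x^2+a_0,\qquad\text{or}\qquad x^3+a_1x+a_0
\]
with coefficients $a_p(z)$.
The types of these points depend only on $a_p(z)$.
\emph{At most one of them is saddle-like}, and the others are hyperbolic sinks.
The saddle-like point exists exactly on the closed set $F_p$ of parameters for which all the roots are real.
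It corresponds to a root $x_p(a_p(z))$ that is continuous on $F_p$.

For each stable separatrix $s$ of $p$, fix a short transversal $\Sigma_s$ near $p$.
For $z\in F_p$, the continuation of $s$ arrives at its singular point from a point
\begin{equation}\label{eq:q}
q_s(z)=Q_s\bigl(x_p(a_p(z)),z\bigr)\in\Sigma_s,
\end{equation}
where $Q_s(x,z)$ is $C^r$-smooth.
To obtain $Q_s$, apply the strong stable manifold theorem~\cite{HPS} to the field $w_z-w_z(\pi_p(x,z))$, written in a local chart.

For a weak focus $p$, let $a_p(z)$ be the divergence of $w_z$ at the continuation of $p$.
Denote by $a$ the collection of all $a_p$, and suppose that $a$ is a submersion.
On a level set of $a$ the singular points keep their types.
There the points $q_s$ and the local unstable separatrices depend $C^r$-smoothly on $z$; for saddle-nodes this follows from the center manifold theorem.
Suppose that $s$ is a connection for some parameter value, so that it coincides with an unstable separatrix $u$.
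Near this value, on the same level set, we have the $C^r$-smooth \emph{splitting} $d_s$: the signed distance along $\Sigma_s$ between $q_s$ and the continuation of $u$.

\begin{definition}
An unfolding of $v\in\D$ is \emph{transversal} if $a$ is a submersion at $0$ and the splittings of all connections of $v$ have independent differentials on $\{a=0\}$.
A family $V\colon B\to\D$ is \emph{transversal} if its germs, and those of its restriction to $\partial B$, are transversal at all points.
\end{definition}

This is the usual transversality to the manifold of fields in which all degeneracies of $v$ survive.
It does not depend on the choices made above.

\subsection{Leontovich--Mayer--Fedorov graphs}

Consider a field with finitely many closed orbits and singular points, the latter of finite multiplicity.
Draw a transversal loop close to each attracting or repelling singular point, on each side of each limit cycle, and on each monodromic side of each polycycle.
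The \emph{LMF graph} consists of the singular points, the limit cycles, these loops, and the boundaries of hyperbolic sectors, continued along orbits and truncated at the loops.
Its edges are oriented, and its vertices and edges are labelled by their type.
See~\cite{GI} for details.

\begin{theorem}[Fedorov~\cite{F}, see also~\cite{GI}]\label{thm:LMF}
Two vector fields whose LMF graphs are isotopic on the sphere are equivalent.
\end{theorem}

\section{Stability of dissipative families}

\subsection{Stability and versality}

\begin{theorem}\label{thm:stable}
For every compact manifold $B$, each transversal family $V\colon B\to\D$ is structurally stable.
Structurally stable families are open and dense in the space of families $B\to\D$.
\end{theorem}

\begin{theorem}\label{thm:versal}
Every $v\in\D$ has a transversal unfolding, and each transversal unfolding of $v$ is a versal deformation.
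\end{theorem}

Both theorems follow from the next two propositions.

\begin{proposition}\label{prop:dense}
Every $v\in\D$ has a transversal unfolding.
Transversal families are dense among families $B\to\D$.
\end{proposition}

\begin{proposition}\label{prop:flow}
Let $\{w_z\}$, $z=(\alpha,\beta)\in(\R^k\times\R^l,0)$, be an unfolding of $v\in\D$ such that $\alpha\mapsto w_{\alpha,0}$ is transversal.
Then near the origin there is a continuous vector field
\[
\xi=\frac{\partial}{\partial\beta_1}+\sum_{j}\xi_j(z)\frac{\partial}{\partial\alpha_j}
\]
with unique integral curves, such that the fields $w_z$ along each integral curve are equivalent to one another.
\end{proposition}

Recall that a continuous vector field with unique integral curves has a continuous local flow.

\begin{proof}[Proof of Theorem~\ref{thm:versal}]
Let $\{v_\alpha\}$ be a transversal unfolding of $v$, and $\{u_\beta\}$ any unfolding of $v$.
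Put $w_{\alpha,\beta}=v_\alpha+u_\beta-v$.
Apply Proposition~\ref{prop:flow} to each coordinate $\beta_i$ in turn.
Starting from $(0,\beta)$, follow the resulting flows to make $\beta_1,\dots,\beta_l$ vanish one by one.
We arrive at a point $(g(\beta),0)$, where $g$ is continuous and $g(0)=0$.
The field $u_\beta=w_{0,\beta}$ is equivalent to $v_{g(\beta)}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:stable}]
By Proposition~\ref{prop:dense}, it suffices to prove the first assertion.
Suppose that $V$ is transversal, and that families $V_n\to V$ are not weakly equivalent to $V$.
Take bump functions $b_n$ on $\R$ with disjoint supports and $b_n(1/n)=1$.
After passing to a subsequence of $V_n$ that converges fast enough,
\[
W(\alpha,t)=V(\alpha)+\sum_n b_n(t)\bigl(V_n(\alpha)-V(\alpha)\bigr)
\]
is smooth, and $W(\cdot,1/n)=V_n$.
We get a contradiction by showing that $W(\cdot,t)$ is weakly equivalent to $V$ for all small $t>0$.

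Cover $B$ by open sets $U_1,\dots,U_N$ such that Proposition~\ref{prop:flow}, with $\beta_1=t$, gives a bounded field $\xi^j$ near $U_j\times\{0\}$.
At a point of $\partial B$, we extend $W$ across the boundary and include the normal coordinate among the $\beta$'s.
Then $\xi^j$ preserves this coordinate.
Let $\{\chi_j\}$ be a partition of unity with $\supp\chi_j\subset U_j$, and put $\psi_j=\chi_1+\dots+\chi_j$, $\psi_0=0$.

Fix a small $t$.
The graphs of $t\psi_{j-1}$ and $t\psi_j$ in $B\times\R$ have slope $O(t)$, and they coincide outside $\supp\chi_j$.
Near $\supp\chi_j\times\{0\}$, each integral curve of $\xi^j$ crosses each of these graphs exactly once, since the height above a graph grows along the curve at rate $1+O(t)$.
Sliding along integral curves from the first graph to the second defines a continuous map that is the identity outside $\supp\chi_j$.
Sliding back gives its inverse.
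We obtain a homeomorphism of $B$, which is a weak equivalence between $W(\alpha,t\psi_{j-1}(\alpha))$ and $W(\alpha,t\psi_j(\alpha))$.
The composition of these $N$ homeomorphisms is a weak equivalence between $V$ and $W(\cdot,t)$.
\end{proof}

\subsection{Melnikov forms}

Consider an unfolding as in Proposition~\ref{prop:flow}.
Let $s$ be a stable separatrix of a saddle-like point $p$ of $v$, and let $z\in F_p$.
Write $w=w_z$, and let $y(\tau)$ be the $w$-orbit with $y(0)=q_s(z)$.
Let $T\in[-\infty,0)$ be the time at which it crosses $\Gamma$; we have $T=-\infty$ if and only if $s$ is a connection.
Put
\begin{equation}\label{eq:weight}
\rho(\tau)=\exp\int_\tau^0\dv w\bigl(y(\tau')\bigr)\,d\tau'\le e^{c\tau},\qquad T\le\tau\le0 .
\end{equation}
For a vector $\zeta\in\R^{k+l}$ and a vector field $\eta$ on $\Gamma$, define
\begin{equation}\label{eq:theta}
\theta_s(z)(\zeta,\eta)=\omega(w,\partial_\zeta Q_s)\big|_{y(0)}
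-\int_T^0\rho(\tau)\,\omega(w,\partial_\zeta w)\big|_{y(\tau)}\,d\tau
-\rho(T)\,\omega(w,\eta)\big|_{y(T)} .
\end{equation}
Here $Q_s$ is differentiated in its second argument only, at the point appearing in~\eqref{eq:q}.
The last term is zero if $T=-\infty$.

\begin{lemma}\label{lem:forms}
The linear form $\theta_s(z)$ depends continuously on $z\in F_p$.
Suppose that $da(\zeta)=0$.
If $s$ is free at $z$, then $\theta_s(z)(\zeta,\eta)$ is a non-zero multiple of $\partial_\zeta e_s-\eta(e_s)$.
If $s$ is a connection at $z$, then it is a non-zero multiple of $\partial_\zeta d_s$.
\end{lemma}

\begin{proof}
The point $q_s(z)$ is continuous in $z$.
Since $w$ is transverse to $\partial M$, the time $T$ is a continuous function of $z$ with values in $[-\infty,0)$.
By~\eqref{eq:weight}, the integrand in~\eqref{eq:theta} is $O(e^{c\tau})$ and the last term is $O(e^{cT})$, uniformly in $z$.
Continuity follows by dominated convergence.

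Let $X(\tau)$ be the derivative along $\zeta$ of a family of orbits that includes $y$.
The variational equation gives
\[
\frac{d}{d\tau}\,\omega(w,X)=\dv w\cdot\omega(w,X)+\omega(w,\partial_\zeta w).
\]
Hence for every finite $\tau_0\in[T,0]$,
\begin{equation}\label{eq:var}
\omega(w,X)\big|_{0}=\rho(\tau_0)\,\omega(w,X)\big|_{\tau_0}+\int_{\tau_0}^0\rho\,\omega(w,\partial_\zeta w)\,d\tau .
\end{equation}
Note that $\omega(w,X)$ does not change if we add a multiple of $w$ to $X$.
Also $\partial_\zeta Q_s=\partial_\zeta q_s$, because $da(\zeta)=0$.

If $s$ is free, apply~\eqref{eq:var} to the continuations of $s$, with $\tau_0=T$.
This gives $\theta_s=\rho(T)\,\omega(w,\partial_\zeta e_s-\eta(e_s))$.

If $s$ coincides with an unstable separatrix $u$, apply~\eqref{eq:var} to the continuations of $u$.
The quantity $\omega(w,X)|_{\tau_0}$ stays bounded as $\tau_0\to-\infty$, because the local unstable or center manifold depends smoothly on the parameter.
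So the integral in~\eqref{eq:theta} equals $\omega(w,\partial_\zeta q_u)$, where $q_u$ is the point of the continuation of $u$ on $\Sigma_s$.
Thus $\theta_s=\omega(w,\partial_\zeta q_s-\partial_\zeta q_u)$.
\end{proof}

Let $\mathcal C$ be the set of connections of $v$.
By Lemma~\ref{lem:forms}, transversality means that the components of $da$ and the forms $\theta_s(0)(\cdot,0)$, $s\in\mathcal C$, are independent on $\R^k$.
Those of them that are defined at a nearby point remain independent there, and free separatrices of $v$ remain free.
This proves the following.

\begin{corollary}\label{cor:open}
For all small $(\alpha,\beta)$, the germ of $w_{\cdot,\beta}$ at $\alpha$ is transversal.
\end{corollary}

\subsection{Proof of Proposition~\ref{prop:dense}}

Each non-hyperbolic singular point of $v$ can be unfolded by adding fields supported near it.
Each connection can be split by adding a field supported near one of its points, away from the singular points and the other connections.
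So there is a finite-dimensional space $E\subset\Vect$ such that $e\mapsto v+e$, $e\in E$, is a transversal unfolding.

Now let $V\colon B\to\D$ be a family.
By Corollary~\ref{cor:open} and compactness, one space $E$ serves for all $v_\alpha$.
Applying the corollary once more, we find a neighbourhood $E'$ of zero in $E$ such that $e\mapsto v_\alpha+e$ is transversal at every $e\in E'$, for every $\alpha\in B$.

Locally, $B\times E'$ splits into finitely many submanifolds according to the types of the singular points.
Cover these submanifolds by countably many charts in which the separatrices have $C^r$-smooth continuations.
In each chart, mark a point on each separatrix, depending smoothly on $z=(\alpha,e)$.
Take any list of distinct unstable separatrices $u_j$ and distinct stable separatrices $s_j$.
Consider the set of tuples $(z,T_1,T_2,\dots)$ such that, for each $j$, the time-$T_j$ map of the flow sends the marked point of $u_j$ to that of $s_j$.
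By transversality, this set is a $C^r$-manifold of dimension at most $\dim B+\dim E$.

By Sard's theorem, almost every $e\in E'$ is a regular value of the projections to $E'$ of all these manifolds and of their parts over $\partial B$.
For such $e$, the family $V+e$ is transversal.
\qed

\subsection{The vector field in the parameter space}

We start the proof of Proposition~\ref{prop:flow}.
Choose a subspace $\mathcal A\subset\R^k$ on which the components of $da$ and the forms $\theta_s(0)(\cdot,0)$, $s\in\mathcal C$, constitute a basis of the dual space.
The free separatrices of $v$ have distinct entrance points.
For each of them, choose a smooth field $\eta_s$ on $\Gamma$ that is non-zero at $e_s$ and vanishes at the other entrance points.
Let $\mathcal H$ be the span of these fields.

We regard $\theta_s(z)$ as a form on the finite-dimensional space $\R^{k+l}\times\mathcal H$.
By Whitney's extension theorem, we can extend it from $F_p$ to a neighbourhood of the origin so that it is continuous everywhere and smooth outside $F_p$.
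Consider the linear system
\begin{equation}\label{eq:system}
da(\zeta)=0,\qquad\theta_s(z)(\zeta,\eta)=0\ \text{ for all }s,
\qquad\text{where }\zeta\in\frac{\partial}{\partial\beta_1}+\mathcal A,\ \ \eta\in\mathcal H .
\end{equation}
At $z=0$ its matrix is square, block triangular and invertible.
So for small $z$ it has a unique solution $(\zeta,\eta)=(\xi(z),\eta(z))$, which is continuous in $z$.
We shall prove that $\xi$ is the required field.

\subsection{Separatrices along integral curves}

Let $z(t)$, $t\in J$, be any integral curve of $\xi$, and write $w_t=w_{z(t)}$.
The map $a$ is constant along this curve.
Hence all $w_t$ have singular points of the same types, and the same list of stable separatrices.

A solution $e(t)$ of the equation $\dot e=\eta(z(t))(e)$ on $\Gamma$ will be called a \emph{marker}.
The right-hand side is smooth in $e$ and continuous in $t$, so markers are defined on all of $J$, and distinct markers never meet.
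By~\eqref{eq:system} and Lemma~\ref{lem:forms}, the entrance point of a stable separatrix follows a marker as long as this separatrix is free.

\begin{lemma}\label{lem:transport}
Let $e$ be a marker, and let $J'\subset J$ be an interval with an endpoint $t_0\in J$.
Let $\Sigma$ be one of the transversals $\Sigma_s$.
Suppose that for $t\in J'$ the $w_t$-orbit of $e(t)$ meets a fixed compact part of the interior of $\Sigma$ at a time $T(t)$ that is continuous on $J'$.
Then either $T$ extends continuously to $t_0$, or $e(t_0)$ lies on a stable separatrix of $w_{t_0}$.
\end{lemma}

\begin{proof}
If $T$ is bounded along some sequence $t\to t_0$, then it extends by the implicit function theorem.
So suppose that $T(t)\to\infty$.
Then the forward $w_{t_0}$-orbit $\gamma$ of $e(t_0)$ stays in $M$, because an orbit that leaves $M$ never returns.

Suppose that the $\omega$-limit set of $\gamma$ contains a regular point.
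Then it contains one outside $\Sigma$.
Draw a short transversal $\Sigma'$ through this point, disjoint from $\Sigma$.
By Lemma~\ref{lem:dichotomy}, we can choose its endpoints on $w_{t_0}$-orbits that have entrance points different from $e(t_0)$.
Then for $t$ close to $t_0$ the $w_t$-orbit of $e(t)$ misses the endpoints of $\Sigma'$.
Therefore its arc over the time interval $[0,T(t)]$ crosses $\Sigma'$ a number of times that is locally constant in $t\in J'$, hence constant near $t_0$.
But this number tends to infinity, since $\gamma$ crosses $\Sigma'$ infinitely often.

Thus $\gamma$ tends to a singular point.
Suppose that $\gamma$ is not a stable separatrix.
Then it tends to a sink or a triple node, or it enters the interior of the parabolic sector of a saddle-node.
The types of singular points do not depend on $t$.
So for $t$ close to $t_0$ the orbit of $e(t)$ is trapped, after a bounded time, in a small neighbourhood of the same point.
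This neighbourhood is disjoint from $\Sigma$, which contradicts $T(t)\to\infty$.
\end{proof}

\begin{lemma}\label{lem:persist}
A stable separatrix that is free for one $t\in J$ is free for all $t\in J$.
If $s$ is a connection of $w_{t_0}$, then its splitting $d_s(z(t))$ vanishes for all $t$ close to $t_0$.
\end{lemma}

\begin{proof}
The set of $t$ for which $s$ is free is open.
Suppose that a component $J'$ of this set has an endpoint $t_0\in J\setminus J'$.
On $J'$, the point $e_s$ follows a marker $e$.
Apply Lemma~\ref{lem:transport} to the time it takes to travel from $e_s$ to $q_s$.
This time does not extend to $t_0$, since $s$ is not free there.
So $e(t_0)$ is the entrance point of a stable separatrix $s'$.
Then $s'$ is free for all $t$ near $t_0$, and its entrance point follows the same marker.
Hence $s'=s$, and $s$ is free at $t_0$ after all.
This proves the first assertion.
In particular, a marker lies on a stable separatrix either for all $t$ or for none.

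Now let $s$ coincide at $t_0$ with an unstable separatrix $u$.
Let $q_u(t)\in\Sigma_s$ be the point of the continuation of $u$, defined for $t$ near $t_0$.
Neither $q_u(t)$ nor $q_s(t)$ lies on an orbit that comes from $\Gamma$.
Suppose that $q_u(t_1)\ne q_s(t_1)$ for some $t_1$ close to $t_0$.
By Lemma~\ref{lem:dichotomy}, between these two points there is a point whose orbit comes from $\Gamma$ and is not a stable separatrix.
Let $e$ be the marker through its entrance point.

Move $t$ from $t_1$ to $t_0$, and continue this intersection of the orbit of $e(t)$ with $\Sigma_s$.
As long as it is defined, it stays strictly between $q_u(t)$ and $q_s(t)$.
By Lemma~\ref{lem:transport}, it is defined all the way to $t_0$.
This is impossible, since $q_u(t_0)=q_s(t_0)$.
\end{proof}

\subsection{End of the proof of Proposition~\ref{prop:flow}}

\emph{Uniqueness of integral curves.}
Take a point $z_0$ near the origin.
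Let $\Lambda$ be the level set of $a$ through $z_0$.
Let $Z\subset\Lambda$ be the set of points near $z_0$ where the splittings of all connections of $w_{z_0}$ vanish.
By Lemma~\ref{lem:persist}, every integral curve through $z_0$ stays in $Z$ for a while.

By Lemma~\ref{lem:forms}, at points of $Z$ the system~\eqref{eq:system} is equivalent to $da(\zeta)=0$ together with the following equations:
\begin{itemize}
\item $\partial_\zeta d_s=0$, if $s$ is a connection at $z_0$;
\item $\partial_\zeta e_s=\eta(e_s)$, if $s$ is free at $z_0$;
\item $\theta_s(z)(\zeta,\eta)=0$, if $s$ belongs to a point $p$ with $z_0\notin F_p$.
\end{itemize}
The new system is non-degenerate at $z_0$, and its coefficients are $C^1$-smooth on $\Lambda$ near $z_0$.
So it defines a $C^1$-smooth vector field on $\Lambda$ that coincides with $\xi$ on $Z$.
Every integral curve of $\xi$ through $z_0$ is locally an integral curve of this smooth field, hence it is unique.

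\smallskip
\emph{Equivalence along integral curves.}
Fix $t_0\in J$ and an LMF graph of $w_{t_0}$, and let $t$ be close to $t_0$.
The singular points keep their types, and the closed orbits persist because they are hyperbolic.
By Lemma~\ref{lem:persist}, all connections persist and no new ones appear.
Therefore the same is true for monodromic polycycles.

The loops of the graph remain transversal.
No closed orbit appears between a loop and its polycycle: together with the polycycle it would bound a region in $M$ with zero flux through the boundary.
So each loop still adjoins the continuation of its limit set.
A separatrix that is not a connection either reaches one of the loops or enters the interior of the parabolic sector of a saddle-node.
Both properties persist.

It remains to exclude new closed orbits elsewhere.
There are none outside $M$, since $a$ is constant.
A closed orbit in $M$ is attracting, so by Lemma~\ref{lem:dichotomy} it attracts some points of $\Gamma$.
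The entrance points of the free separatrices cut $\Gamma$ into finitely many pieces, which move continuously with $t$.
All points of one piece have the same $\omega$-limit set, because the corresponding basins are open.
Following one point in each piece, we see that for $t$ close to $t_0$ this limit set is the continuation of the one for $t_0$.
So there are no new closed orbits.

Thus the LMF graphs of $w_t$ and $w_{t_0}$ are isotopic.
By Theorem~\ref{thm:LMF}, the equivalence class of $w_t$ is locally constant, hence constant on $J$.
\qed

\section{Three sources of instability}

\subsection{Lenses}

We use a variant of the building block of~\cite{GKS,GK}.
A \emph{nest} is a hyperbolic singular point surrounded by $n\ge1$ hyperbolic cycles.
We treat it as a single attractor or repeller, according to its outer cycle.
In each example, different nests have different $n$.
Then any equivalence between fields close to the example sends each nest to itself; this way of tagging a phase portrait is suggested in~\cite[Sec.~2.2]{GK}.

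A \emph{lens} is a vector field on a disc $\Delta$ that points outwards on $\partial\Delta$ and has the following phase portrait.
\begin{itemize}
\item A saddle $L$ has a separatrix loop $\ell$. Its characteristic number $\lambda$, the absolute value of the ratio of the negative eigenvalue to the positive one, is greater than one.
\item The other stable separatrix of $L$ comes from a repelling nest $O'$. The other unstable separatrix $u$ leaves $\Delta$.
\item Inside the loop there are a source $O$ and two saddles $I_1$, $I_2$. All stable separatrices of $I_1$ and $I_2$ come from $O$.
\item One unstable separatrix $\gamma_j$ of $I_j$ winds onto $\ell$. The other one tends to an attracting nest $N_j$, which lies in the disc bounded by the stable separatrices of $I_j$.
\end{itemize}
We call $\{O,I_1,I_2\}$ the \emph{core} of the lens.
The nests $N_j$ identify $I_1$, $I_2$ and $O$, so equivalences preserve these three points.

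In a perturbed lens, let $\eps$ be the splitting of the loop into separatrices $\ell^u$ and $\ell^s$, with $\eps>0$ when $\ell^u$ passes outside $\ell^s$.
Consider the following property of a saddle:
\begin{equation}\label{eq:star}
\text{one stable separatrix comes from $O'$, and the other comes from the core.}
\end{equation}
If $\eps\le0$, no saddle has this property.
If $\eps>0$, then $L$ has it.
In the latter case, the orbits from the core leave $\Delta$ through an open arc $A\subset\partial\Delta$ whose endpoints lie on $u$ and $\ell^u$.
The length $\delta$ of this arc satisfies
\begin{equation}\label{eq:delta}
\ln\delta\sim\lambda\ln\eps\qquad\text{as }\eps\to0+ .
\end{equation}

Draw a closed transversal inside the loop and close to it.
Identify it with $\R/\Z$ so that $\gamma_1$ and $\gamma_2$ cross it at $0$ and $1/2$.
For $\eps>0$, the separatrix $\ell^s$ crosses this transversal in backward time.
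Counting the turns of $\ell^s$, we lift the crossing point to a continuous real function $\vartheta$ of the parameters on $\{\eps>0\}$.
The asymptotics of sparkling connections, see~\cite[Lemma~4]{IKS} and~\cite[Sec.~3.2]{GKS}, give
\begin{equation}\label{eq:turns}
|\vartheta|\sim\frac{\ln\ln(1/\eps)}{\ln\lambda}\qquad\text{as }\eps\to0+ .
\end{equation}

Once $L$ is identified, the phase portrait determines which of the sets $\{0\}$, $(0,\frac12)$, $\{\frac12\}$, $(\frac12,1)$ contains $\vartheta\bmod1$.
Indeed, either $\ell^s$ is one of the $\gamma_j$, or we read off the cyclic order at $O$ of $\ell^s$ and the separatrices of $I_1$ and $I_2$.

\subsection{The examples}

Each example contains two lenses $\Delta_1$, $\Delta_2$; their objects carry the index $i=1,2$.
All unspecified saddles are taken to be dissipative.
For each example we list the parameters that unfold its degeneracies.

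\smallskip
\emph{(a) An expanding saddle.}
Reverse time in $\Delta_2$, and glue the two discs along their boundaries so that $u_1=u_2$.
Everything said about lenses applies to $\Delta_2$ in reversed time, and $L_2$ is an expanding saddle.
The parameters are $\eps_1$, $\eps_2$ and the splitting $\sigma$ of the connection $u_1=u_2$.
This is the graph ``ears'' or ``glasses'' of~\cite{GKS}.

\smallskip
\emph{(b) A semi-stable cycle.}
Take a cycle of multiplicity two.
On its attracting side, place the two lenses and a saddle whose stable separatrices come from $O_1'$ and $O_2'$.
The unstable separatrices of this saddle wind onto the cycle, as do $u_1$ and $u_2$.

On the repelling side, place a sink and two Cherry cells.
Each cell consists of a saddle $R_j$ and a source from which one stable separatrix of $R_j$ comes.
The other stable separatrix $s_1$ of $R_1$ comes from the cycle.
The other stable separatrix $s_2$ of $R_2$ coincides with an unstable separatrix of $R_1$.
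The remaining unstable separatrices tend to the sink.

The parameters are $\eps_1$, $\eps_2$, the splitting $\sigma$ of the connection from $R_1$ to $R_2$, and a parameter $\nu$ such that the cycle is semi-stable for $\nu=0$ and disappears for $\nu>0$.
We choose the sign of $\sigma$ so that for $\sigma<0$ the separatrix $s_2$ comes from the source of the first cell.
For $\sigma>0$, it passes near $R_1$ in backward time and then follows $s_1$ at a distance $g$.
Here $\ln g\sim(\ln\sigma)/\lambda_R$, where $\lambda_R$ is the characteristic number of $R_1$.
We put $g=0$ for $\sigma=0$.

\smallskip
\emph{(c) A triple saddle.}
Take a triple saddle whose two strong stable separatrices are $u_1$ and $u_2$, and whose unstable separatrices tend to a common attracting nest.
As in Section~\ref{sub:transversal}, the nearby singular points correspond to the roots of $x^3+a_1x+a_0$, and we have transversals $\Sigma_1,\Sigma_2$ with points $Q_i(x,z)$ on them.
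The parameters are $\eps_1,\eps_2,a_0,a_1$ and the signed distances $\sigma_i$ from $u_i$ to $Q_i(0,z)$ along $\Sigma_i$.

When there are three distinct roots, they give two saddles and a sink between them.
Let $g$ be the distance between these saddles.
The strong stable foliation of a center manifold is $C^1$-smooth, see~\cite{IY}.
Hence on each $\Sigma_i$ the distance between the stable separatrices of the two saddles is comparable to $g$.

\begin{theorem}\label{thm:unstable}
In each of the three examples, take a family with base a small closed ball $B$ on which the listed parameters are coordinates that vanish at the center.
Thus $\dim B=3$, $4$ or $6$.
In a neighbourhood of this family, the ratio $\ln\lambda_1/\ln\lambda_2$, computed at the point where all the listed parameters vanish, is an invariant of weak equivalence.
No family in this neighbourhood is structurally stable.
\end{theorem}

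The construction puts no restriction on the germ of the field at the expanding saddle, the cycle of multiplicity two, or the triple saddle.

\subsection{Proof of Theorem~\ref{thm:unstable}}

The last assertion follows from the invariance of the ratio, since we can change $\lambda_1$ alone by a perturbation that preserves the separatrices of $L_1$.

Let $h$ be a weak equivalence between families $V$ and $\tilde V$ from the neighbourhood.
Objects related to $\tilde V$ carry a tilde.
Fix a large $n$, and consider a path $z(\tau)$, $\tau\to0+$, in the base of $V$ with
\[
\eps_1=\tau,\qquad\eps_2=\tau^{n^2}.
\]
The other parameters are chosen as follows.
\begin{itemize}
\item[(a)] $\sigma=\pm\tau^n$, with the sign for which the closure of $A_2$ lies in $A_1$.
\item[(b)] $\nu=0$ and $\sigma=\tau^n$. Then $\delta_2\ll g\ll\delta_1$.
\item[(c)] $a_0=0$, $a_1=-\tau^{2n}$, $\sigma_2=0$ and $\sigma_1=\pm\tau^{n/2}$. We choose the sign so that both new saddles have a stable separatrix passing through $A_1$. Both unstable separatrices of $L_2$ tend to the new sink.
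\end{itemize}
These claims follow from~\eqref{eq:delta} for large $n$ and small $\tau$.

In each case, along the path $L_i$ is the only saddle with property~\eqref{eq:star} for the lens $\Delta_i$.
So the field $\tilde v_{h(z(\tau))}$ also has exactly one such saddle.
Hence $\tilde\eps_i>0$ at $h(z(\tau))$, and the equivalence sends $L_i$ to $\tilde L_i$.
It follows that the continuous function $\vartheta_i(z(\tau))-\tilde\vartheta_i(h(z(\tau)))$ never takes a value in $\frac12+\Z$.
Therefore it is bounded.
In particular $|\tilde\vartheta_i|\to\infty$, so $\tilde\eps_i\to0$ along the image of the path.

\begin{lemma}\label{lem:compare}
Along $h(z(\tau))$ we have $\tilde\delta_2=O(\tilde\delta_1)$, and all the listed parameters of $\tilde V$ tend to zero.
\end{lemma}

Assume this lemma for a moment.
By~\eqref{eq:turns} and the boundedness of $\vartheta_i-\tilde\vartheta_i$,
\[
\ln\ln\frac1{\tilde\eps_i}\sim\frac{\ln\tilde\lambda_i}{\ln\lambda_i}\,\ln\ln\frac1\tau,\qquad i=1,2,
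\]
where the characteristic numbers are taken at the points specified in the theorem.
By the lemma and~\eqref{eq:delta}, $\ln\ln(1/\tilde\eps_2)\ge\ln\ln(1/\tilde\eps_1)-O(1)$.
Hence $\ln\tilde\lambda_2/\ln\lambda_2\ge\ln\tilde\lambda_1/\ln\lambda_1$.
Exchanging $V$ and $\tilde V$ gives the opposite inequality, and the theorem follows.

\begin{proof}[Proof of Lemma~\ref{lem:compare}]
(a) Both stable separatrices of $L_2$ come from the core of $\Delta_1$, so the same holds for $\tilde L_2$.
Thus $\tilde A_2\subset\tilde A_1$, which gives $\tilde\delta_2\le\tilde\delta_1$ and $\tilde\sigma\to0$.

(b) Let $G_i$ be the set of parameters for which three saddles outside the core of $\Delta_i$ have a stable separatrix coming from this core.
These saddles can only be $L_i$, $R_1$ and $R_2$.
So $G_i$ is the set where $\nu>0$, $\sigma>0$, $\eps_i>0$, and both $s_1$ and $s_2$ pass through $A_i$.
The map $h$ sends $G_i$ to $\tilde G_i$, and $\{\nu=0\}$ to $\{\tilde\nu=0\}$.

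For $\nu>0$, consider the transition map between fixed closed transversals on the two sides of the vanished cycle.
Its derivative is bounded above and below uniformly in the parameters.
This is the usual distortion estimate for the iterates of a fundamental interval of the Poincar\'e map, which have bounded total length.
As $\nu\to0+$, the image of any given point goes around the second transversal infinitely many times.
Hence there is a constant $C$ such that at interior points of $B$ with $\nu=0$ and $\eps_i>0$,
\[
\sigma\ge0,\ \delta_i>Cg\quad\Longrightarrow\quad z\in\overline{G_i}\quad\Longrightarrow\quad\sigma\ge0,\ \delta_i\ge g/C .
\]
The same holds for $\tilde V$.
Our path lies in $\overline{G_1}\setminus\overline{G_2}$, so its image lies in the corresponding set for $\tilde V$.
Therefore $\tilde\nu=0$, $\tilde\sigma\ge0$ and $\tilde\delta_2\le C\tilde g\le C^2\tilde\delta_1$.
In particular $\tilde g\to0$, so $\tilde\sigma\to0$.

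(c) Equivalent fields have the same number of singular points.
So along the image of the path the triple saddle splits into two saddles and a sink.
Both saddles have a stable separatrix coming from the core of $\Delta_1$, that is, passing through $\tilde A_1$.
Hence $\tilde g=O(\tilde\delta_1)$.
Both unstable separatrices of $\tilde L_2$ tend to the new sink, since it is the only sink outside the nests.
So they cross $\Sigma_2$ between the stable separatrices of the two saddles, and $\tilde\delta_2=O(\tilde g)$.
Finally, $\tilde\delta_1\to0$ and $\tilde g\to0$ imply that $\tilde a_0$, $\tilde a_1$, $\tilde\sigma_1$ and $\tilde\sigma_2$ tend to zero.
\end{proof}

\section{Further questions}

\subsection{Families with few parameters}

Theorem~\ref{thm:unstable} gives no lower bounds for the number of parameters.
\begin{itemize}
\item What is the least number of parameters for which instability occurs in the presence of only a triple saddle, or only a semi-stable cycle?
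\end{itemize}

\subsection{Global criteria}

Our hypotheses concern singular points and closed orbits one at a time.
Many families outside $\D$ are of course stable, for instance all generic one-parameter families.
The problem of listing all unstable three-parameter families~\cite{GKS,Do} is not solved here.
\begin{itemize}
\item For fields with both dissipative and expanding saddles, which configurations of separatrices have stable generic unfoldings?
\item Is a transversal unfolding of $v\in\D$ determined, up to weak equivalence, by the number of parameters and the phase portrait of $v$, with its singular points and strong stable manifolds labelled?
\end{itemize}

\subsection{Other surfaces}

The forms~\eqref{eq:theta} make sense for area-contracting fields on any oriented surface with boundary.
However, a stable separatrix may then be non-trivially recurrent, and our proofs of density and of uniqueness of integral curves do not cover this case.
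\begin{itemize}
\item Does Theorem~\ref{thm:stable} hold for area-contracting fields on surfaces of positive genus?
\end{itemize}

\begin{thebibliography}{99}

\bibitem{ALGM} A.\,Andronov, E.\,Leontovich, I.\,Gordon, A.\,Maier, \emph{Theory of bifurcations of dynamic systems on a plane}, Wiley, 1973.

\bibitem{AAIS} V.\,Arnold, V.\,Afrajmovich, Yu.\,Ilyashenko, L.\,Shilnikov, \emph{Bifurcation theory}, in: Dynamical Systems V, Encyclopaedia Math. Sci. 5, Springer, 1994.

\bibitem{Do} A.\,Dorovskiy, Bifurcations and structural stability of generic PC-HC families, arXiv:2605.12636.

\bibitem{Du} A.\,Dukov, Bifurcations of the `heart' polycycle in generic 2-parameter families, \emph{Trans. Moscow Math. Soc.} 79 (2018), 209--229.

\bibitem{F} R.\,Fedorov, Upper bounds for the number of orbital topological types of planar polynomial vector fields ``modulo limit cycles'', \emph{Proc. Steklov Inst. Math.} 254 (2006).

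\bibitem{GI} N.\,Goncharuk, Yu.\,Ilyashenko, Large bifurcation supports, arXiv:1804.04596.

\bibitem{GIS} N.\,Goncharuk, Yu.\,Ilyashenko, N.\,Solodovnikov, Global bifurcations in generic one-parameter families with a parabolic cycle on $S^2$, \emph{Mosc. Math. J.} 19 (2019), 709--737.

\bibitem{GK} N.\,Goncharuk, Yu.\,Kudryashov, Families of vector fields with many numerical invariants, arXiv:2003.01269.

\bibitem{GKS} N.\,Goncharuk, Yu.\,Kudryashov, N.\,Solodovnikov, New structurally unstable families of planar vector fields, arXiv:1908.02693.

\bibitem{HPS} M.\,Hirsch, C.\,Pugh, M.\,Shub, \emph{Invariant manifolds}, Lecture Notes in Math. 583, Springer, 1977.

\bibitem{IKS} Yu.\,Ilyashenko, Yu.\,Kudryashov, I.\,Schurov, Global bifurcations in the two-sphere: a new perspective, \emph{Invent. Math.} 213 (2018), 461--506.

\bibitem{IMS} Yu.\,Ilyashenko, S.\,Minkov, I.\,Shilin, New numerical invariants of an unfolding of a polycycle ``tears of the heart'', arXiv:2511.03062.

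\bibitem{IS} Yu.\,Ilyashenko, N.\,Solodovnikov, Global bifurcations in generic one-parameter families with a separatrix loop on $S^2$, \emph{Mosc. Math. J.} 18 (2018), 93--115.

\bibitem{IY} Yu.\,Ilyashenko, S.\,Yakovenko, Finitely smooth normal forms of local families of diffeomorphisms and vector fields, \emph{Russian Math. Surveys} 46:1 (1991), 1--43.

\bibitem{MP} I.\,Malta, J.\,Palis, Families of vector fields with finite modulus of stability, in: Lecture Notes in Math. 898, Springer, 1981, 212--229.

\bibitem{So} J.\,Sotomayor, Generic one-parameter families of vector fields on two-dimensional manifolds, \emph{Publ. Math. IH\'ES} 43 (1974), 5--46.

\bibitem{St} V.\,Starichkova, Global bifurcations in generic one-parameter families on $S^2$, \emph{Regul. Chaotic Dyn.} 23 (2018), 767--784.

\bibitem{Su} D.\,Sullivan, Cycles for the dynamical study of foliated manifolds and complex manifolds, \emph{Invent. Math.} 36 (1976), 225--255.

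\end{thebibliography}

\end{document}
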